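\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{remnn}{Remark}
\newtheorem*{notnn}{Notation}

\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sf}{sf}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cip}[2]{\langle #1,#2\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
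\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{The topology of zero modes of magnetic Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the set of magnetic fields on $\R^3$, or on $\S^3$, whose Dirac operator has no zero mode is weakly homotopy equivalent to $\Z\times BU$. In particular, two such fields can be joined without meeting a zero mode if and only if the spectral flow between them vanishes. More generally, the set of fields with at most $\kappa$ zero modes is weakly equivalent to the corresponding set of abstract self-adjoint operators. The same statements hold for the volume-preserving rearrangements of any one smooth non-zero field, for instance a flux tube along an arbitrary knot. Knotting, linking and helicity therefore put no constraint on zero modes: every such field can be rearranged to have any given spectral flow, or any given number of zero modes.
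\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Portmann, Sok and Solovej \cite{PSS1,PSS2,PSS3} used the spectral flow to produce zero modes of three-dimensional Dirac operators from magnetic fields concentrated on links. Their formulas involve linking numbers and writhes. Sok and Solovej \cite{SS} then asked whether the knot type of a field line also contributes, and showed that it does not for iterated torus knots. Two general questions lie behind these works.
\begin{enumerate}
\item Is the spectral flow the only topological reason for the presence of zero modes?
\item What does the topology of the field lines determine about zero modes?
\end{enumerate}

In this paper we answer both questions for non-singular fields. For paths of fields, the spectral flow is the only obstruction to avoiding zero modes. For families with more parameters, the only obstruction is its $K$-theoretic analogue, and every value of the obstruction occurs. All this remains true if the field may only be moved by incompressible flows. Such flows preserve the knot types of the field lines, their linking and the helicity.

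\medskip
\paragraph{\textbf{Overview}}
Zero modes are responsible for the collapse of heavy atoms in a self-generated magnetic field \cite{FLL}. In the plane they are counted by the total flux \cite{AC}. In dimension three the first example is due to Loss and Yau \cite{LY}. Kernels of arbitrary dimension were found in \cite{AMN,ES}, for fields built on the Hopf fibration; in these examples the dimension grows with the helicity. Upper bounds on the dimension are given in \cite{BEL}, and lower bounds on the size of a field with a zero mode in \cite{FL,WZ}.

The set of all fields with zero modes has been studied locally. Its complement contains an open dense set \cite{BE}. Elton \cite{El} proved that the potentials with exactly $m$ zero modes form a submanifold of codimension $m^2$ for $m=1,2$. Zero modes thus occur on walls, which cut the space of fields into chambers. The spectral flow \cite{APS} counts the walls crossed by a path, with signs. It was not known whether it distinguishes the chambers. For related questions in which the metric varies instead of the field, see \cite{Da,GP,AD}.

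Several ideas in the proof are borrowed. The absence of zero modes under a mirror symmetry is the invertible double of \cite[Chapter~9]{BW}, used for local deformations in \cite{ADH}. The transversality of a multiple eigenvalue is Arnold's condition, as developed in \cite{CdV}. Shrinking a resonant potential is the classical way to obtain a point interaction \cite{AGHH}. Our oscillating diffeomorphisms are corrugations in the sense of \cite{Gr}; see \cite{EPP} for convex integration with volume-preserving maps. The use of homotopy theory to force large kernels goes back to \cite{AJ}.

\begin{remnn}
We work in $\R^3$. The $L^{3/2}$-norm of the field, the kernel of the Dirac operator and the spectral flow are conformally invariant, so the results hold equally on the round sphere $\S^3$ (see \cite[Section~4]{ES}).
\end{remnn}

\begin{notnn}
We write $\bB_r$ for the closed ball of radius $r$ about $0\in\R^3$, and $\hat x=x/|x|$. The Pauli matrices are $\sigma=(\sigma_1,\sigma_2,\sigma_3)$. Inner products are antilinear in the first variable. All maps and families are continuous.
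\end{notnn}

\subsection{Definition of the Dirac operators}
Let $D=\sigma\cdot(-i\nabla)$, $F=D/|D|$ and $\cH=\dot H^{1/2}(\R^3)^2$. We call \emph{potentials} the elements of
\[
\cV:=L^3\big(\R^3,\Herm(\C^2)\big).
\]
By Sobolev's inequality, $D^{-1}V$ is compact on each of $L^2$, $\cH$ and $\dot H^1$, with norm at most $C\norm{V}_3$. A \emph{zero mode} of $V$ is a solution $\psi\in H^1(\R^3)^2$ of $(D+V)\psi=0$. One gets the same solutions in $\cH$ or in $\dot H^1$.\footnote{The operator $1+D^{-1}V$ has index $0$ on these spaces and on their dense subspace $H^1$. Passing to $H^1$ can only decrease its kernel and increase that of its transpose.} Their number $\nul V$ is therefore the dimension of the kernel of
\[
Q(V):=F+K(V),\qquad K(V):=|D|^{-1}V .
\]
This is the bounded self-adjoint operator on $\cH$ which represents the form of $D+V$.

Let $\cB$ be the Banach space of divergence-free fields in $L^{3/2}(\R^3,\R^3)$. For $B\in\cB$, the Biot--Savart formula gives a vector potential $A_B\in L^3$. The Dirac operator of $B$ is $D+\sigma\cdot A_B$. For an integer $\kappa\ge0$, we write $\cV_\kappa$ and $\cB_\kappa$ for the open sets of potentials and of fields with at most $\kappa$ zero modes.

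\subsection{The abstract model}\label{sec:model}
Let $\cQ$ be the affine space of all self-adjoint compact perturbations of $F$, with the norm topology, and let
\[
\cQ_\kappa:=\{Q\in\cQ,\ \dim\ker Q\le\kappa\}.
\]
The topology of these sets is classical \cite{PS,BW}. Let $E\subset\cH$ be finite-dimensional and $F$-invariant. The \emph{truncation} of $Q$ to $E$ is $q\oplus F|_{E^\perp}$, where $q$ is the compression of $Q$ to $E$. As $E$ increases to $\cH$, the truncation converges to $Q$, uniformly on compact subsets of $\cQ$. So the homotopy groups of $\cQ_\kappa$ are the limits of those of the corresponding sets of Hermitian matrices.

For $\kappa=0$ these sets retract onto unions of Grassmannians, and $\cQ_0\simeq\Z\times BU$. The component of $Q$ is labelled by its \emph{index} $\iota(Q)$: the number of negative eigenvalues of $q$ minus that of $F|_E$, for $E$ large. The spectral flow along any path in $\cQ$ from $Q$ to $Q'$ is $\iota(Q)-\iota(Q')$. For $B,B'\in\cB_0$ we denote it by $\Sf(B,B')$.

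The Hermitian matrices with a kernel of dimension $N$ form a manifold of codimension $N^2$. Hence $\cQ_\kappa$ is $((\kappa+1)^2-2)$-connected for $\kappa\ge1$. For all $\kappa$, the components of $\cQ_\kappa$ are simply connected.

\subsection{Rearrangements}
Let $\cG$ be the group of compactly supported volume-preserving diffeomorphisms of $\R^3$, with the inductive limit $C^\infty$-topology. It is weakly contractible by the theorems of Hatcher \cite{Ha} and Moser \cite{Mo}. If $B\in\cB$ is smooth and $g\in\cG$, we call $g_*B$ a \emph{rearrangement} of $B$. These are the fields into which an ideal incompressible fluid can carry $B$ \cite{AK}. We set
\[
\cG_\kappa(B):=\{g\in\cG,\ g_*B\in\cB_\kappa\}.
\]

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $\kappa\ge0$.
\begin{enumerate}
\item The map $\cB_\kappa\to\cQ_\kappa$, $B\mapsto Q(\sigma\cdot A_B)$, is a weak homotopy equivalence.
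\item For every smooth $B\in\cB$, $B\neq0$, the map $\cG_\kappa(B)\to\cB_\kappa$, $g\mapsto g_*B$, is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. The case $\kappa=0$ answers the first question.

\begin{theorem}
The set $\cB_0$ of fields without zero modes is weakly equivalent to $\Z\times BU$. Two fields $B,B'\in\cB_0$ lie in the same chamber if and only if $\Sf(B,B')=0$, and every integer occurs as a spectral flow. Each chamber has $\pi_{2k}=\Z$ and $\pi_{2k-1}=0$ for $k\ge1$.
\end{theorem}

The second question has the following answer.

\begin{corollary}\label{cor}
Let $B\in\cB$ be smooth and non-zero.
\begin{enumerate}
\item Every chamber contains a rearrangement of $B$.
\item Two elements $g,g'$ of $\cG_0(B)$ can be joined by an incompressible flow along which no zero mode occurs if and only if $\Sf(g_*B,g'_*B)=0$.
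\item For every $N\ge0$, some rearrangement of $B$ has exactly $N$ zero modes.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (3) with $N\ge1$ needs an argument. We have $\pi_{N^2-1}(\cQ_N)=0$. On the other hand, let $\dim E=N$. The sphere of all $q\oplus F|_{E^\perp}$ with $\norm q=1$ is not null-homotopic in $\cQ_{N-1}$. Otherwise, after truncation, we would get a map from $\S^{N^2}$ to a space of Hermitian matrices which meets $\{\dim\ker\ge N\}$ once, transversally. A generic extension to the ball misses the strata with $\dim\ker>N$. The preimage of the remaining stratum would be a compact curve with one boundary point. Hence $\cG_N(B)\ne\cG_{N-1}(B)$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} applies to the smoothed magnetic links of \cite{PSS3}, whatever the link and the non-zero fluxes. The singular links themselves are not in $\cB$, and we do not treat the singular loop of \cite{SS}. We also have no control of the energy of the rearrangements. By \cite{BEL}, their $L^{3/2}$-norm must grow with $N$.
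\end{rem}

\subsection{Organization of the paper}
Section~\ref{sec:main} states five auxiliary lemmas and deduces Theorem~\ref{thm:main} from them. Section~\ref{sec:osc} shows how oscillating fields and rearrangements reproduce an arbitrary potential. Section~\ref{sec:res} constructs a resonator, that is, a potential with a large kernel whose splitting is under complete control. The remaining lemmas are proved in Section~\ref{sec:aux}. The appendix contains the transversality calculation for the resonator.

\section{Proof of the main theorem}\label{sec:main}

\subsection{Strategy}
We first prove the result for matrix potentials, changing them only in a small ball. We then reproduce these changes with magnetic fields.

The difficulty is that $K(V)$ is a local form, so it cannot approximate a general compact perturbation. We insert instead a very small resonator. It acts as a finite set of hidden modes with a freely chosen Hamiltonian $\mu$, coupled to the Taylor coefficients of the spinor at one point. Given $Q=Q(V)$, we choose $\mu$ so that the hidden modes imitate $-Q\oplus Q$. We then pass from one bracketing to the other in
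\[
Q\oplus(-Q\oplus Q)=(Q\oplus-Q)\oplus Q,
\]
where each bracket is made invertible by a coupling. At the end, the kernel is carried by a hidden copy of $Q$, which can be deformed like an abstract operator. The resonator itself is created from nothing, together with its mirror image.

\subsection{Auxiliary lemmas}
Two standard facts are used throughout.

\emph{Stability.} Given a norm-compact set of Fredholm operators $L$ with $\dim\ker L\le\kappa$, there is $\delta>0$ such that any subspace on which $\norm{Lu}\le\delta\norm u$ has dimension at most $\kappa$. In particular, a family close to a compact family in $\cQ_\kappa$ is linearly homotopic to it in $\cQ_\kappa$.

\emph{Unique continuation} \cite{Je}. If $V$ is locally bounded, a solution of $(D+V)\psi=0$ in $H^1_{\mathrm{loc}}(\R^3)^2$ which vanishes on a non-empty open set is zero.

For $U\in\cV$, $\eps>0$ and $a\in\R^3$, we define the rescaled potential and the mirror image by
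\[
U^{\eps,a}(x):=\eps^{-1}U\big((x-a)/\eps\big),\qquad
\overline U(x):=-\sigma_3U(x_1,x_2,-x_3)\sigma_3,
\]
and we write $U^\eps=U^{\eps,0}$. Clearly $\nul U^{\eps,a}=\nul U$.

\begin{lemma}[Mirror]\label{lem:mirror}
We have $\nul\overline U=\nul U$. If this number is $0$, then $\iota(Q(\overline U))=-\iota(Q(U))$. If $U$ is bounded and $\overline U=U$, then $\nul U=0$.
\end{lemma}

\begin{lemma}[Juxtaposition]\label{lem:juxt}
Let $\cC\subset\cV_\kappa$ and $\cU\subset\cV_0$ be compact. There is $\eps_0>0$ such that
\[
V+U_1^{\eps_1,a_1}+U_2^{\eps_2,a_2}\in\cV_\kappa
\]
whenever $V\in\cC$, $U_1,U_2\in\cU\cup\{0\}$ and $\eps_1,\eps_2\le\eps_0\min(1,|a_1-a_2|)$.
\end{lemma}

Let $\cM_l$ be the space of $\C^2$-valued homogeneous polynomials $w$ of degree $l$ with $Dw=0$. Let $\cP_n:=\bigoplus_{l\le n}\cM_l$, with the inner product of $L^2(\S^2)^2$.

\begin{lemma}[Resonator]\label{lem:res}
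Let $n\ge0$. There is a smooth map $m\mapsto W(m)$, from a neighborhood of $0$ in $\Herm(\cP_n)$ to the bounded potentials supported in $\bB_{1/2}$, such that $\nul W(m)=\dim\ker m$. Moreover, there is an isomorphism $w\mapsto z_w$ from $\cP_n$ onto the zero modes of $W(0)$ for which
\begin{equation}\label{eq:first}
\int\cip{z_v}{(W(m)-W(0))z_w}=\cip v{mw}+O(\norm m^2).
\end{equation}
\end{lemma}

From now on $W(m)$ denotes the map constructed in Section~\ref{sec:res}. Given $n_0\le n$, let $\Gamma_\eps$ act on $\cM_l\subset\cP_n$ as $\eps^{\min(l,n_0)+1}$. For $\mu\in\Herm(\cP_n)$ we put
\[
W_{\eps,\mu}:=\big(W(\Gamma_\eps\mu\Gamma_\eps)\big)^\eps,
\]
provided $\Gamma_\eps\mu\Gamma_\eps$ is in the domain of $W$.

\begin{lemma}[Coupling]\label{lem:coup}
For each $n_0$ there is a bounded map $c:\cH\to\cP_{n_0}$ with the following properties. If $D\psi=0$ in the interior of $\bB_2$, then $c\psi$ is the Taylor polynomial of order $n_0$ of $\psi$ at $0$. Let $n\ge n_0$, and let $\cC\subset\cV$ be a compact set of potentials vanishing on $\bB_2$. Define
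\[
M(V,\mu):=\begin{pmatrix}Q(V)&-c^*\\-c&\mu\end{pmatrix}\quad\text{on }\cH\oplus\cP_n .
\]
\begin{enumerate}
\item If $\dim\ker M(V,\mu)\le\kappa$ on a compact subset of $\cC\times\Herm(\cP_n)$, then $V+W_{\eps,\mu}\in\cV_\kappa$ on this subset for all small $\eps$.
\item If $\cC\subset\cV_\kappa$, there is $\delta>0$ such that $V+W_{\eps,\mu}\in\cV_\kappa$ whenever $V\in\cC$, $\eps\le\delta$, $\norm{\mu^{-1}}\le\delta$ and $W_{\eps,\mu}$ is defined.
\end{enumerate}
\end{lemma}

The last lemma treats both parts of Theorem~\ref{thm:main} at once. Let $\cX$ be $\cB$ or $\cG$. In the second case, fix a smooth field $B\in\cB$ and a point $x_0$ with $B(x_0)\ne0$. To $f\in\cX$ we attach a potential $V[f]$ and a point $a(f)$:
\[
V[f]=\sigma\cdot A_f,\ \ a(f)=0\ \ (\cX=\cB),\qquad
V[f]=\sigma\cdot A_{f_*B},\ \ a(f)=f(x_0)\ \ (\cX=\cG).
\]
Let $\cX_\kappa:=\{f,\ V[f]\in\cV_\kappa\}$.

\begin{lemma}[Simulation]\label{lem:sim}
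For every compact $\cC\subset\cX$ there is $r>0$ with the following property. Let $X$ be a compact metric space and $Y\subset X$ a closed subset. Let $f:X\to\cC$ and $U:X\to\cV$. Assume that each $U_p$ is supported in $\bB_r$, that $U=0$ on $Y$, and that
\begin{equation}\label{eq:target}
p\mapsto V[f_p]+U_p(\,\cdot-a(f_p))
\end{equation}
has values in $\cV_\kappa$. Then there is $f':X\to\cX_\kappa$, equal to $f$ on $Y$, such that $V[f']$ is homotopic to \eqref{eq:target} in $\cV_\kappa$.
\end{lemma}

\subsection{Removing zero modes}

\begin{proposition}\label{prop:ext}
Let $X$ be a closed ball of dimension $\ge0$, let $V:X\to\cV$ have locally bounded values, and let $r>0$. Assume that the restriction of $Q(V)$ to $\partial X$ extends to a map $\widetilde Q:X\to\cQ_\kappa$. Then there are $\varrho:X\to X$ and $U:X\to\cV$ such that $\varrho=\mathrm{id}$ and $U=0$ on $\partial X$, each $U_p$ is supported in $\bB_r$, and $V_{\varrho(p)}+U_p\in\cV_\kappa$ for all $p\in X$.
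\end{proposition}

\begin{proof}
We only consider families, indexed by $p$ in $X$ or $\partial X$, which agree with $V_p$ outside $\bB_r$. Call such a family on $\partial X$ \emph{fillable} if it is homotopic, through such families with values in $\cV_\kappa$, to the boundary value of such a family $X\to\cV_\kappa$. It suffices to show that $V|_{\partial X}$ is fillable: one then runs the homotopy in a collar of $\partial X$.

Setting $V_p$ equal to $0$ on a very small ball is a uniformly small change in $L^3$. We make this change and add the corresponding small operator to $\widetilde Q_p$. After a dilation, we may thus assume that $r\ge2$ and that $V_p=0$ on $\bB_2$. We write $Q_p=Q(V_p)$.

\medskip
\paragraph{\emph{Step 1: an invertible double}}
A non-trivial zero mode of $V_p$ is analytic in the interior of $\bB_2$, and non-zero there by unique continuation. So for $n_0$ large, the map $c$ of Lemma~\ref{lem:coup} is injective on $\ker Q_p$. This condition is open in $p$ and persists when $n_0$ increases. We can therefore choose one $n_0$ for all $p\in X$.

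Put $S=c^*c$. For real $s\ne0$, the equation $(Q_p+isS)\psi=0$ gives $\norm{c\psi}^2=0$ by taking an imaginary part, and then $\psi=0$. As the index is $0$, the operator $Q_p+isS$ is invertible. Equivalently,
\begin{equation}\label{eq:double}
\begin{pmatrix}Q_p&sS\\ sS&-Q_p\end{pmatrix}\ \text{is invertible for }p\in X,\ s\ne0 .
\end{equation}
For $0\le\phi\le\pi/2$ and $Q'\in\cQ$, consider
\[
L(p,\phi,Q'):=\begin{pmatrix}Q_p&S\cos\phi&0\\ S\cos\phi&-Q_p&S\sin\phi\\0&S\sin\phi&Q'\end{pmatrix}.
\]
Its kernel has dimension at most $\kappa$ in the following two cases:
\begin{equation}\label{eq:cases}
\text{(a)}\quad p\in X,\ \phi=0,\ Q'=\widetilde Q_p;\qquad
\text{(b)}\quad p\in\partial X,\ Q'=Q_p .
\end{equation}
In case (a), $L$ is the direct sum of $\widetilde Q_p$ and of \eqref{eq:double} with $s=1$. In case (b), a rotation of the first and third components turns $L$ into the same direct sum.

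\medskip
\paragraph{\emph{Step 2: choice of the hidden Hamiltonian}}
Take a finite-dimensional $F$-invariant space $E$ containing the range of $c^*$. Denote by $q_p$ and $q'$ the compressions of $Q_p$ and $Q'$ to $E$. By stability, we can choose $E$ so large that the bounds for \eqref{eq:cases} survive when the last two diagonal entries of $L$ are replaced by $-q_p$ and $q'$, acting on $E$. We also require that the compression of \eqref{eq:double} be invertible for $p\in X$ and $\frac12\le s\le1$.

Choose $n$ so large that $\cP_n$ splits orthogonally as
\[
\cP_n\cong\cP_{n_0}\oplus\cP_{n_0}\oplus E\oplus E\oplus\C^d,
\]
where the first summand is the actual subspace $\cP_{n_0}$. For $\phi<\pi/2$ define
\[
\mu(p,\phi,Q'):=\frac1{\cos^2\phi}\left[
\begin{pmatrix}0&1&0&0\\1&0&c&0\\0&c^*&-q_p&S\sin\phi\\0&0&S\sin\phi&q'\end{pmatrix}\oplus1\right].
\]
Let $(\psi;w_1,w_2,e_1,e_2,e_3)$ be in the kernel of $M(V_p,\mu)$. Then $e_3=0$, $w_2=\cos^2\phi\;c\psi$ and $w_1=-ce_1$. The remaining equations say that $(\psi,e_1/\cos\phi,e_2/\cos\phi)$ is in the kernel of the compressed operator $L$. So $\dim\ker M(V_p,\mu)\le\kappa$ in both cases \eqref{eq:cases}.

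The same elimination shows that $\mu(p,\phi,Q_p)$ is invertible for all $p\in X$ when $\sin\phi\ge\frac12$, with an inverse of norm $O(\cos^2\phi)$. Let $\delta$ be given by Lemma~\ref{lem:coup}(2) for $\cC=V(\partial X)$. For invertible $\mu$ we have
\[
\ker M(V_p,\mu)\cong\ker(Q_p-c^*\mu^{-1}c).
\]
After decreasing $\delta$, this has dimension at most $\kappa$ when $p\in\partial X$ and $\norm{\mu^{-1}}\le\delta$. Fix $\phi_0<\pi/2$ with $\norm{\mu(p,\phi_0,Q_p)^{-1}}\le\delta$ on $X$. Let $\mu_*$ be the value of this matrix at the center of $X$.

Starting from the constant $\mu_*$ on $\partial X$, we now follow
\[
\mu(\tau p,\phi_0,Q_{\tau p})\ \ (\tau\text{ from }0\text{ to }1),\qquad\text{then}\qquad
\mu(p,\phi,Q_p)\ \ (\phi\text{ from }\phi_0\text{ to }0).
\]
The result extends to $X$ as $\mu(p,0,\widetilde Q_p)$. Throughout, $\dim\ker M(V_p,\mu)\le\kappa$. By Lemma~\ref{lem:coup}(1), the family $V_p+W_{\eps,\mu_*}$ is fillable for some $\eps\le\delta$.

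\medskip
\paragraph{\emph{Step 3: removal of the resonator}}
Let $W_*:=W(\Gamma_\eps\mu_*\Gamma_\eps)$. It belongs to $\cV_0$ by Lemma~\ref{lem:res}. For $\eps'\le\eps$ we have $W_*^{\eps'}=W_{\eps',\mu'}$ with $\norm{\mu'^{-1}}\le\norm{\mu_*^{-1}}\le\delta$. By Lemma~\ref{lem:coup}(2), shrinking the resonator is a homotopy in $\cV_\kappa$. Hence $V_p+W_*^{\eps'}$ is fillable for every $\eps'\le\eps$.

Let $\eps_0\le\min(\eps,1)$ be given by Lemma~\ref{lem:juxt} for $\cC=V(\partial X)$ and $\cU=\{W_*,\overline{W_*}\}$. Put $a=(0,0,1)$. The homotopy and the filling of $V_p+W_*^{\eps_0}$ form a compact subset of $\cV_\kappa$. By Lemma~\ref{lem:juxt}, we may add $\overline{W_*}^{\,\eps_1,a}$ to all its members if $\eps_1$ is small enough. On $\partial X$ we may then increase $\eps_1$ to $\eps_0$. So $V_p+U_*$ is fillable, where
\[
U_*:=W_*^{\eps_0}+\overline{W_*}^{\,\eps_0,a}.
\]
By the choice of $\eps_0$ again, $V_p+U_*^\lambda$ is fillable for all $0<\lambda\le1$.

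The potential $U_*$ is a translate of a mirror-symmetric one. By Lemma~\ref{lem:mirror}, the segment $\{\tau U_*,\ 0\le\tau\le1\}$ lies in $\cV_0$. For $\lambda$ small, Lemma~\ref{lem:juxt} gives $V_p+\tau U_*^\lambda\in\cV_\kappa$ for all $\tau\in[0,1]$ and $p\in\partial X$. Letting $\tau$ go to $0$ shows that $V|_{\partial X}$ is fillable.
\end{proof}

\subsection{Realizing homotopy classes}

\begin{proposition}\label{prop:real}
Let $V\in\cV$ be locally bounded, let $r>0$, and let $Y$ be a point or a sphere. Every map $Y\to\cQ_\kappa$ is homotopic in $\cQ_\kappa$ to a map $p\mapsto Q(V+U_p)$ with $U_p$ supported in $\bB_r$.
\end{proposition}

\begin{proof}
Let $q$ be a family of Hermitian $d\times d$ matrices on $Y$ with $\dim\ker q_p\le\kappa$. We call \emph{stabilization of $q$} any family homotopic in $\cQ_\kappa$ to $q_p\oplus R$. Here $\C^d$ is embedded isometrically in $\cH$, and $R$ is a fixed invertible operator on the orthogonal complement. We call $\iota(1\oplus R)$ the index of the stabilization.

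Two stabilizations of $q$ with the same index are homotopic. Indeed, a path of unitaries of the form $1+$finite rank moves both embeddings to the same one, with $F$-invariant range. The two operators $R$ then lie in the same component. By truncation, the given map is a stabilization of some $q$. So it suffices to realize a stabilization of $q$ with arbitrary index.

\medskip
\paragraph{\emph{One stabilization}}
Take $n$ with $\dim\cP_n\ge d$ and put $m_p=q_p\oplus1\in\Herm(\cP_n)$. Let $G$ be the positive operator on $Z=\ker Q(W(0))$ for which $w\mapsto G^{-1}z_w$ is an isometry. Let $G_\tau=\tau^{-1/2}G\oplus1$ on $Z\oplus Z^\perp$. By \eqref{eq:first},
\[
G_\tau\,Q(W(\tau m_p))\,G_\tau\longrightarrow m_p\oplus Q(W(0))|_{Z^\perp}\qquad(\tau\to0),
\]
in norm and uniformly in $p$. Congruence along the segment from $1$ to $G_\tau$ preserves $\cQ_\kappa$. So $Q(W(\tau m_p))$ is a stabilization of $q$ for small $\tau$.

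\medskip
\paragraph{\emph{Indices add}}
Suppose that $Q(U_p)$ is a stabilization of $q$ with index $i$, and let $V'\in\cV_0$. We claim that for small $\eps$, $Q(V'+U_p^\eps)$ is a stabilization of $q$ with index $i+\iota(Q(V'))$.

Truncate $Q(V')$ to $F+K'$ on a large space $E'$. Truncate the whole homotopy from $Q(U_p)$ to $q_p\oplus R$ to $F+K_{p,s}$ on a large space $E\supset\C^d$. The dilation $T_\eps\psi=\eps^{-1}\psi(\cdot/\eps)$ is unitary on $\cH$, commutes with $F$, tends weakly to $0$, and satisfies $K(U^\eps)=T_\eps K(U)T_\eps^*$. Hence $T_\eps|_E$ is within $o(1)$ of an isometry $T:E\to E'^\perp$ commuting with $F$. It follows that $Q(V'+U_p^\eps)$ is as close as we wish to the value at $s=0$ of the block-diagonal homotopy
\[
F+K'+TK_{p,s}T^*.
\]
The stability constant of this homotopy does not depend on $T$, and stays bounded below as $E$ and $E'$ increase. Its value at $s=1$ proves the claim.

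\medskip
\paragraph{\emph{Conclusion}}
Consider the indices $\iota(Q(U))$ of compactly supported $U\in\cV_0$. By the claim, they are closed under addition. By Lemma~\ref{lem:mirror}, they are closed under change of sign. The first step with $q=\pm1$ shows that they include two consecutive integers. So they exhaust $\Z$.

Proposition~\ref{prop:ext}, with $X$ a point and $\kappa=0$, changes $V$ inside $\bB_r$ into an element of $\cV_0$. Adding a small copy of a suitable $U$ gives this element any prescribed index. We finally add a still smaller copy of $W(\tau m_p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It is enough to show that $\Phi:\cX_\kappa\to\cQ_\kappa$, $\Phi(f)=Q(V[f])$, is a weak equivalence for both $\cX=\cB$ and $\cX=\cG$.

Let $X$ be a ball of dimension $k+1\ge1$, and let $f:\partial X\to\cX_\kappa$ be such that $\Phi\circ f$ is null-homotopic. If $\cX=\cB$, we first mollify, so that all the fields are smooth. We extend $f$ to a map $X\to\cX$, radially if $\cX=\cB$, and by weak contractibility if $\cX=\cG$. Let $r$ be given by Lemma~\ref{lem:sim} for $\cC=f(X)$.

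The potentials $V_p:=V[f_p](\,\cdot+a(f_p))$ are smooth. Translations preserve the number of zero modes and can be undone by a homotopy, so $Q(V)|_{\partial X}$ is null-homotopic in $\cQ_\kappa$. Proposition~\ref{prop:ext} provides $\varrho$ and $U$. Lemma~\ref{lem:sim}, applied to $f\circ\varrho$ and $U$, then extends $f|_{\partial X}$ to a map $X\to\cX_\kappa$.

Thus $\Phi$ is injective on $\pi_0$ and on all homotopy groups. In particular the components of $\cX_\kappa$, like those of $\cQ_\kappa$, are simply connected. For surjectivity we may therefore ignore base points. It follows from Proposition~\ref{prop:real} and Lemma~\ref{lem:sim}, applied to the constant family $f=0\in\cB$ or $f=\mathrm{id}\in\cG$. \qed

\section{Oscillating magnetic fields}\label{sec:osc}

\subsection{Helical fields act as electric potentials}

\begin{lemma}\label{lem:helix}
Let $V\in\cV$ and $g,h\in C_c^\infty(\R^3,\R)$. Put
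\[
A^\nu:=\nu^{1/2}\big(g\cos\nu x_3,\ h\sin\nu x_3,\ 0\big).
\]
For large $\nu$ there is an isomorphism $G$ of $\dot H^1$ such that
\[
(D+V+\sigma\cdot A^\nu)\,G=D+V+gh+O(\nu^{-1/2})
\]
as operators from $\dot H^1$ to $L^2$. The error is uniform for $V,g,h$ in compact sets.
\end{lemma}

\begin{proof}
Write $z=\nu x_3$ and $\sigma\cdot A^\nu=\nu^{1/2}N_0$. Set
\[
N_1=h\cos z\;\sigma_1+g\sin z\;\sigma_2,\qquad N_2=-\tfrac14(g^2-h^2)\cos2z .
\]
Treating $z$ as an independent variable, we find
\[
-i\sigma_3\partial_zN_1+N_0=0,\qquad -i\sigma_3\partial_zN_2+N_0N_1=gh .
\]
Let $G$ be multiplication by $1+\nu^{-1/2}N_1+\nu^{-1}N_2$. This matrix is smooth, invertible for large $\nu$, and equal to $1$ outside a compact set. The two identities account for the terms of order $\nu^{1/2}$ and $1$. What remains is $\sum_j\sigma_j(G-1)(-i\partial_j)$, plus a matrix function of $L^3$-norm $O(\nu^{-1/2})$.
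\end{proof}

\subsection{Rearrangements act as vector potentials}
Let $B$ be smooth with $B(x_0)\ne0$. On a neighborhood $\Omega$ of $x_0$ there are flow-box coordinates $(y_1,y_2,\theta)$ in which the volume form is $\d y_1\wedge\d y_2\wedge\d\theta$ and $B=\partial_\theta$. The flux form of $B$ is then $\beta=\d y_1\wedge\d y_2$. All this remains true if $\theta$ is replaced by $\theta+y_1$ or by $\theta+y_2$.

\begin{lemma}\label{lem:wiggle}
Let $g,h\in C_c^\infty(\Omega,\R)$. Put $\phi_1=\nu^{-3/2}g\sin\nu\theta$ and $\phi_2=-2\nu^{-3/2}h\cos\nu\theta$. Let $\Psi_s$ be the flow of the divergence-free field
\[
v=\big(\partial_\theta\phi_1,\ \partial_\theta\phi_2,\ -\partial_1\phi_1-\partial_2\phi_2\big).
\]
Then $\Psi_1^*\beta=\beta+\d(gh\,\d\theta+e)$, where the one-form $e$ vanishes outside the supports of $g$ and $h$, and $\norm e_\infty=O(\nu^{-1/2})$. The bound is uniform for $g,h$ in compact sets.
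\end{lemma}

\begin{proof}
By Cartan's formula,
\[
\Psi_1^*\beta-\beta=\d\int_0^1\Psi_s^*(v_1\,\d y_2-v_2\,\d y_1)\,\d s .
\]
In the coordinates $(y_1,y_2,\nu\theta)$, the field $v$ is $O(\nu^{-1/2})$ in $C^2$. So in these coordinates $\Psi_s=\mathrm{id}+sv+O(\nu^{-1})$ in $C^1$. In the original coordinates this gives, for $j=1,2$,
\[
v_j\circ\Psi_s=v_j+O(\nu^{-1}),\qquad \Psi_s^*\d y_j=s\,\partial_\theta v_j\,\d\theta+O(1).
\]
The integrand is therefore
\[
s(v_1\partial_\theta v_2-v_2\partial_\theta v_1)\,\d\theta+O(\nu^{-1/2})=2s\,gh\,\d\theta+O(\nu^{-1/2}).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sim}}
If $\cX=\cB$, any $r$ will do. If $\cX=\cG$, choose $r$ such that $a(f)+\bB_{2r}\subset f(\Omega)$ for all $f\in\cC$.

A partition of unity on $X$ approximates $U$, uniformly in $L^3$, by a family in a finite-dimensional space of smooth potentials, supported in the interior of $\bB_{2r}$ and vanishing for $p$ near $Y$. By stability we may assume that $U$ has this form. Write $U_p=u_p+\sigma\cdot b_p$ with $u_p$ scalar. Choose cut-off functions $h_p$ supported in $\bB_{2r}$, with $h_pu_p=u_p$ and $h_p=0$ for $p$ near $Y$.

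Let $A_p^\nu$ be the helical potential of Lemma~\ref{lem:helix} with amplitudes $(u_p,h_p)$. Replace $U_p$ in \eqref{eq:target} by
\[
(1-s^2)u_p+\sigma\cdot(b_p+sA_p^\nu),\qquad0\le s\le1 .
\]
For $\nu$ large this is a homotopy in $\cV_\kappa$, by Lemma~\ref{lem:helix} and stability. We are thus reduced to a family $V[f_p]+\sigma\cdot A_p$. Here $A_p$ is smooth, supported in $a(f_p)+\bB_{2r}$, and zero for $p$ near $Y$.

If $\cX=\cB$, we take $f'_p=f_p+\curl A_p$. The Biot--Savart potential of $f_p'$ differs from the one above by the gradient of a smooth bounded function. Adding a multiple of this gradient does not change the number of zero modes, which gives the homotopy.

Let now $\cX=\cG$. View $A_p$ as a one-form and write
\[
f_p^*A_p=\sum_{j=1}^3g_{j,p}\,\d\theta_j,\qquad(\theta_1,\theta_2,\theta_3)=(\theta+y_1,\ \theta+y_2,\ \theta).
\]
Choose cut-offs $h_p\in C_c^\infty(\Omega)$ with $h_pg_{j,p}=g_{j,p}$ and $h_p=0$ for $p\in Y$. Choose smooth periodic functions $\zeta_1,\zeta_2,\zeta_3$ with disjoint supports, such that each $\zeta_j^2$ has mean $1$. We apply Lemma~\ref{lem:wiggle} in the coordinates $(y_1,y_2,\theta_j)$, with amplitudes $g_{j,p}\zeta_j(\lambda\theta)$ and $h_p\zeta_j(\lambda\theta)$. The three flows have disjoint supports. So the product $\Psi_p\in\cG$ of their time-one maps satisfies
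\[
\Psi_p^*\beta=\beta+\d(f_p^*A_p+e_p),\qquad
e_p=\sum_j\big(\zeta_j(\lambda\theta)^2-1\big)g_{j,p}\,\d\theta_j+O_\lambda(\nu^{-1/2}).
\]

Put $f'_p=f_p\circ\Psi_p^{-1}$, which equals $f_p$ on $Y$. Up to a gradient, treated as before, $V[f'_p]$ equals $V[f_p]+\sigma\cdot A_p+\sigma\cdot(f_p)_*e_p$. Let $\lambda\to\infty$, with $\nu$ large depending on $\lambda$. The last term stays bounded, is supported in a fixed ball, and tends weakly to $0$ uniformly in $p$. Restriction from $\cH$ to $L^2$ of a ball is compact, so the contribution of this term to $Q$ tends to $0$ in norm. Stability ends the proof. \qed

\section{Dirac operators with a resonator}\label{sec:res}

\subsection{Multipole expansion}
For $w\in\cM_l$, let $w^\sharp(x):=i\sigma\cdot x\,|x|^{-2l-3}w(x)$, and extend $\sharp$ linearly. We recall the standard partial wave decomposition \cite[Section~4.6]{Th}. The spaces $\cM_l$ and $\cM_l^\sharp$, $l\ge0$, form an orthogonal decomposition of $L^2(\S^2)^2$. Each $\cM_l$ is the irreducible representation of $SU(2)$ of spin $l+\frac12$. With $t=\log|x|$, $\lambda=l+1$ and $w\in\cM_l$,
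\begin{equation}\label{eq:polar}
D\Big[\frac{\alpha(t)+\beta(t)\,i\sigma\cdot\hat x}{|x|}\,w(\hat x)\Big]
=\frac{(\beta'+\lambda\beta)-(\alpha'-\lambda\alpha)\,i\sigma\cdot\hat x}{|x|^2}\,w(\hat x).
\end{equation}
In particular $Dw^\sharp=0$ away from the origin.

Let $W$ be a bounded potential supported in $\bB_{1/2}$, and let $\psi$ solve $(D+W)\psi=0$ near $\bB_1$. Then $P:=\psi+D^{-1}W\psi$ is a free solution near $\bB_1$. The remainder $-D^{-1}W\psi$ is a decaying free solution outside $\bB_{1/2}$, so it has the form $R^\sharp$ there. We regard $P$ and $R$ as elements of the Hilbert sum $\bigoplus_l\cM_l\subset L^2(\S^2)^2$, and call $(P,R)$ the \emph{data} of $\psi$. Their components in $\cP_n$ and $\cP_n^\perp$ carry the subscripts $\le n$ and $>n$.

If $\psi'$ is a solution for another such potential $W'$, Green's formula on $\bB_1$ gives
\begin{equation}\label{eq:green}
\int\cip{\psi'}{(W'-W)\psi}=\cip{P'}{R}-\cip{R'}{P}.
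\end{equation}
In particular $\cip vR=-\int\cip v{W\psi}$ for $v\in\cM_l$.

\subsection{A radial potential with $n+1$ resonant channels}\label{sec:radial}
Consider a scalar potential $k(t)/|x|$, with $k$ bounded and compactly supported. By \eqref{eq:polar}, the equation in the channel $l$ is
\[
\alpha'=\lambda\alpha+k\beta,\qquad\beta'=-k\alpha-\lambda\beta .
\]
Write $g_l=\alpha+i\beta=\rho_le^{-i\theta_l}$ for a real solution. Then
\begin{equation}\label{eq:prufer}
\theta_l'=k-\lambda\sin2\theta_l,\qquad\rho_l'=\lambda\rho_l\cos2\theta_l .
\end{equation}
The solution regular at $0$ enters the support of $k$ with $\theta_l=0$. It is a zero mode exactly when it leaves the support with $\alpha=0$.

Fix $k_0\in(n+1,n+2)$ such that the numbers $\omega_l=\sqrt{k_0^2-(l+1)^2}$, $0\le l\le n$, are rationally independent. This excludes only countably many $k_0$, since the $\omega_l$ are linearly independent analytic functions of $k_0$. Where $k=k_0$ and $l\le n$, the function $g_l$ is a combination of $e^{\pm i\omega_lt}$. Its angle $\theta_l$ is increasing and gains $2\pi$ per period. Moreover $\rho_l^2$ is a constant plus a non-zero oscillation of frequency $2\omega_l$.

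Consider first $k=k_0+\eta$ on $[-2,-1]$, and solve \eqref{eq:prufer} backwards from $\theta_l(-1)=\pi/2$. At $\eta=0$, the differential of $\eta\mapsto\theta_l(-2)$ is $-\rho_l(-2)^{-2}\int\eta\rho_l^2$. The functions $\rho_0^2,\dots,\rho_n^2$ are linearly independent. So the vectors $(\theta_l(-2))_{l\le n}$ obtained with $\norm\eta_\infty<n+2-k_0$ contain an open subset of the torus $(\R/2\pi\Z)^{n+1}$.

Next take $k=k_0$ on $[-2-T,-2]$, and start with $\theta_l=0$. By Kronecker's theorem, the angles at $t=-2$ lie in this open set for some $T>0$. We take this $T$ and the corresponding $\eta$, and set $k=0$ elsewhere. This defines a bounded potential $W_0$, supported in $\bB_{1/2}$.

For $l\le n$, every regular solution for $W_0$ in the channel $l$ has $P=0$, and has $R\ne0$ unless it is trivial. For $l>n$ we have $|k|<\lambda$, so that $(\alpha^2-\beta^2)'\ge0$. A non-trivial regular solution in such a channel thus has $P\ne0$. Consequently the zero modes of $W_0$ are the solutions $z_w$ with data $(0,w)$, $w\in\cP_n$.

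\begin{lemma}\label{lem:trans}
Every Hermitian form on $\cP_n$ can be written $(v,w)\mapsto\int\cip{z_v}{Uz_w}$, with $U$ a bounded potential supported in $\bB_{1/2}$.
\end{lemma}

The proof is a calculation, given in Appendix~\ref{app}.

\subsection{Proof of Lemma~\ref{lem:res}}
Let $W$ be a bounded potential supported in $\bB_{1/2}$. On $L^2(\bB_{1/2})^2\oplus\cP_n$, consider
\[
G_W(\psi,P_0):=\big(\psi+D^{-1}W\psi-P_0,\ R_{\le n}\big),
\]
where $R_{\le n}$ is defined by $\cip v{R_{\le n}}=-\int\cip v{W\psi}$ for $v\in\cP_n$. This operator is Fredholm of index $0$ and affine in $W$. Every solution with data $(P,R)$ satisfies
\[
G_W(\psi,P_{\le n})=(P_{>n},R_{\le n}).
\]
Conversely, an element of $\ker G_W$ extends to a solution with $P_{>n}=0$ and $R_{\le n}=0$. By Section~\ref{sec:radial}, $G_{W_0}$ is injective. So $G_W$ has a uniformly bounded inverse for $W$ near $W_0$ in $L^\infty$.

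For such $W$ and for $w\in\cP_n$, let $z_w^W$ be the unique solution with $P_{>n}=0$ and $R_{\le n}=w$. Denote its component $P_{\le n}$ by $s(W)w$. The matrix $s(W)$ is smooth in $W$, and $s(W_0)=0$. Formula \eqref{eq:green} gives
\[
\int\cip{z_v^{W'}}{(W'-W)z_w^W}=\cip{s(W')v}{w}-\cip v{s(W)w}.
\]
Hence $s(W)$ is Hermitian, and the differential of $s$ at $W_0$ is the map of Lemma~\ref{lem:trans}. Since it is onto, the inverse function theorem gives a smooth map $W(m)$ with
\[
W(0)=W_0,\qquad s(W(m))=m .
\]
This proves \eqref{eq:first}. The zero modes of $W(m)$ are the solutions with $P=0$, that is, the $z_w^{W(m)}$ with $mw=0$. \qed

\medskip
The bound on $G_W^{-1}$ also shows that every solution for $W(m)$ satisfies
\begin{equation}\label{eq:resest}
\begin{gathered}
\norm{P_{\le n}-mR_{\le n}}\le C\norm{P_{>n}},\\
\norm{R_{>n}}+\norm\psi_{L^2(\bB_{1/2})}\le C\big(\norm{R_{\le n}}+\norm{P_{>n}}\big),
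\end{gathered}
\end{equation}
with $C$ independent of $m$.

\section{Proof of the auxiliary lemmas}\label{sec:aux}

\subsection{Mirror images (Proof of Lemma~\ref{lem:mirror})}
The involution $J\psi(x)=\sigma_3\psi(x_1,x_2,-x_3)$ is unitary on $\cH$ and anticommutes with $D$. Thus $Q(\overline U)=-JQ(U)J$ and $F=-JFJ$, which gives the first two claims.

If $\overline U=U$, the space of zero modes is $J$-invariant. Let $\psi$ be a zero mode with $J\psi=\pm\psi$. On the plane $x_3=0$ we have $\sigma_3\psi=\pm\psi$. Green's formula on a half-space gives
\[
0=\int_{x_3=0}\cip\psi{\sigma_3\psi}=\pm\int_{x_3=0}|\psi|^2 .
\]
So the restriction of $\psi$ to either half-space, extended by $0$, is again a zero mode. It vanishes by unique continuation. \qed

\subsection{Separated potentials (Proof of Lemma~\ref{lem:juxt})}
Let $T_j\psi=\eps_j^{-1}\psi((\cdot-a_j)/\eps_j)$. These operators are unitary on $\cH$ and commute with $F$. Put $K_0=K(V)$ and $K_j=K(U_j^{\eps_j,a_j})=T_jK(U_j)T_j^*$.

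As $\eps_0\to0$, the operators $T_1$, $T_2$ and $T_1^*T_2$ tend weakly to $0$, uniformly in the allowed parameters. To see this, conjugate by $|D|^{1/2}$ and test on compactly supported continuous functions in $L^2$. The operators $K(V)$ and $K(U_j)$ range over a compact set of compact operators. Therefore $\norm{K_iFK_j}\to0$ for $i\ne j$, and
\[
F\,Q\big(V+U_1^{\eps_1,a_1}+U_2^{\eps_2,a_2}\big)=(1+FK_1)(1+FK_2)\,FQ(V)+o(1).
\]
The factors $1+FK_j=T_jFQ(U_j)T_j^*$ have uniformly bounded inverses. Stability ends the proof. \qed

\subsection{A shrinking resonator (Proof of Lemma~\ref{lem:coup})}
Let $\vartheta(|x|)$ be smooth, equal to $0$ near the origin and to $1$ for $|x|\ge1$. We define $c$ by
\[
\cip v{c\psi}:=\int\cip{D(\vartheta v^\sharp)}{\psi},\qquad v\in\cP_{n_0}.
\]
By \eqref{eq:polar}, $D(\vartheta v^\sharp)=\vartheta'(|x|)\,|x|^{-2l-2}v$ for $v\in\cM_l$. Orthogonality on spheres shows that $c\psi$ is the Taylor polynomial of $\psi$ if $\psi$ is free near $\bB_1$. It also shows that $c(\vartheta w^\sharp)=0$ for all $w\in\cP_{n_0}$.

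Let $\eps\le1$ and let $\psi$ be a zero mode of $V+W_{\eps,\mu}$, with data $(P,R)$. Put $u=-D^{-1}V\psi\in\cH$. Then $\psi=u+R^\sharp$ outside $\bB_{\eps/2}$. The spinor $u$ is free inside $\bB_2$, where it coincides with $P$. Thus $\norm P\le C\norm u_{\cH}$, and
\begin{equation}\label{eq:u}
(D+V)u=-VR^\sharp .
\end{equation}
Since $V$ vanishes on $\bB_2$, we have $\norm{VR_1^\sharp}_{\dot H^{-1/2}}\le C\norm V_3\norm{R_1}$ for every $R_1\in\bigoplus_l\cM_l$.

Let $\Lambda_\eps$ act on $\cM_l$ as $\eps^{l+1}$. The spinor $\eps\psi(\eps x)$ is a solution for $W(\Gamma_\eps\mu\Gamma_\eps)$ with data $(\Lambda_\eps P,\Lambda_\eps^{-1}R)$. Put
\[
w:=\Gamma_\eps\Lambda_\eps^{-1}R_{\le n}\in\cP_n .
\]
Then \eqref{eq:resest} gives
\begin{gather*}
\norm{\Lambda_\eps P_{\le n}-\Gamma_\eps\mu w}\le C\eps^{n+2}\norm P,\\
\norm{R_{>n}}\le C\eps^{n+2}\big(\norm{\Gamma_\eps^{-1}w}+\norm P\big).
\end{gather*}
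Let $\Pi$ be the orthogonal projection onto $\cP_{n_0}$. On $\cP_n$ we have $\norm{\Gamma_\eps^{-1}}\le\eps^{-n-1}$ and $\Gamma_\eps^{-1}\Lambda_\eps=\Pi+O(\eps)$. Consequently
\begin{equation}\label{eq:limit}
\norm{\Pi P-\mu w}\le C\eps\norm P,\qquad\norm{R-\Pi w}\le C\eps\big(\norm w+\norm P\big),
\end{equation}
with $C$ independent of $\mu$ and $\eps$. The linear map $\psi\mapsto(u,w)$ is injective. Indeed, if $u=0$ and $w=0$, then $P=R=0$, and $\psi$ also vanishes on $\bB_{\eps/2}$ by \eqref{eq:resest}.

\medskip
\paragraph{\emph{Proof of (1)}}
Put $\chi=u+\vartheta(\Pi w)^\sharp$. The norms of $(\chi,w)$ and $(u,w)$ are equivalent. By \eqref{eq:u},
\[
(D+V)\chi-D\big(\vartheta(\Pi w)^\sharp\big)=-V(R-\Pi w)^\sharp,\qquad c\chi=\Pi P .
\]
With \eqref{eq:limit}, this says that $\norm{M(V,\mu)(\chi,w)}\le C\eps\norm{(\chi,w)}$. By stability, the zero modes span a space of dimension at most $\kappa$ when $\eps$ is small.

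\medskip
\paragraph{\emph{Proof of (2)}}
If $\eps\le\delta$ and $\norm{\mu^{-1}}\le\delta$, then \eqref{eq:limit} gives $\norm w+\norm R\le C\delta\norm u$. So $\psi\mapsto u$ is injective, and $\norm{Q(V)u}\le C\delta\norm u$ by \eqref{eq:u}. For small $\delta$, stability gives the result. \qed

\appendix

\section{Proof of Lemma~\ref{lem:trans}}\label{app}

Let $Z(x):\cP_n\to\C^2$ be the map $w\mapsto z_w(x)$. If the lemma fails, there is a non-zero $T\in\Herm(\cP_n)$ with $Z(x)TZ(x)^*=0$ on $\bB_{1/2}$. We restrict this identity to the shell where $k=k_0$.

\medskip
\paragraph{\emph{Radial part}}
Let $\pi_\pm=\frac12(1\pm\sigma\cdot\hat x)$, and let $\ev_l:\cM_l\to\C^2$ be evaluation at $\hat x$. With a suitable real normalization of $g_l$, we have on $\cM_l$
\[
|x|\,\pi_+Z(x)=g_l(t)\,\pi_+\ev_l,\qquad|x|\,\pi_-Z(x)=\overline{g_l(t)}\,\pi_-\ev_l .
\]
We claim that the $(n+1)^2$ functions $g_l\overline{g_{l'}}$ are linearly independent. They are trigonometric polynomials, so we may check this on $\R$. The $\omega_l$ are rationally independent, so distinct unordered pairs $\{l,l'\}$ share no non-zero frequency. For $l=l'$, the function $|g_l|^2$ is not constant. For $l\ne l'$, the function $g_l\overline{g_{l'}}$ has no constant term. It is independent of its conjugate because $\theta_l-\theta_{l'}=(\omega_l-\omega_{l'})t+O(1)$ is not constant. This proves the claim.

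It follows that each block $T_{ll'}:\cM_{l'}\to\cM_l$ of $T$ satisfies
\begin{equation}\label{eq:ang}
\pi_\pm\ev_l\,T_{ll'}\,\ev_{l'}^*\,\pi_\pm=0\qquad\text{for all }\hat x\in\S^2 .
\end{equation}

\paragraph{\emph{Angular part}}
Put $j=l+\frac12$ and $j'=l'+\frac12$. The solutions of \eqref{eq:ang} form an $SU(2)$-invariant subspace of $\mathrm{Hom}(\cM_{l'},\cM_l)$, in which all spins are integers. If this subspace is not trivial, it contains a non-zero $\Theta$ of weight $0$ which is an eigenvector of the Casimir operator.

In the weight bases, $\Theta$ is diagonal, with entries $\Theta_m$, $|m|\le\min(j,j')$. The Casimir operator maps $\Theta$ to
\[
\big(j(j+1)+j'(j'+1)\big)\Theta-2J_3\Theta J_3-J_+\Theta J_--J_-\Theta J_+ .
\]
So the $\Theta_m$ obey a three-term recursion with non-zero off-diagonal coefficients.

At $\hat x=(0,0,1)$, the two components of $\ev_l$ are multiples of the coordinates along the weights $\pm\frac12$. Neither multiple is zero. Indeed, the two components are exchanged, up to phases, by a half-turn about the first axis followed by $x\mapsto-x$; and if both vanished, equivariance would give $\cM_l=0$. Thus \eqref{eq:ang} gives $\Theta_{1/2}=\Theta_{-1/2}=0$, and the recursion gives $\Theta=0$. Hence every block of $T$ vanishes, a contradiction. \qed

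\end{document}
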